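# A Weyl law for the metric entropy of Sobolev and Hölder balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** By theorems of Kolmogorov–Tikhomirov and Birman–Solomyak, the $\varepsilon$-entropy of the unit ball of $W^r_p(\Omega)$ in $L_q(\Omega)$, $\Omega\subset\mathbb R^n$, has order $\varepsilon^{-n/r}$. We prove that it is asymptotic to a constant times $\varepsilon^{-n/r}$ whenever the embedding is compact. For the homogeneous classes, the constant depends on $\Omega$ only through its volume. The proof is a Dirichlet–Neumann bracketing for covering numbers.

## 1. The problem and the results

Functions are real-valued, logarithms are natural, cubes are axis-parallel, and $\Omega\subset\mathbb R^n$ is a bounded connected Lipschitz domain. Fix $r>0$ and $1\le p,q\le\infty$ with
$$s:=\frac rn,\qquad \delta:=s-\frac1p+\frac1q>0 .$$
This is exactly the range in which $W^r_p(\Omega)\hookrightarrow L_q(\Omega)$ is compact.

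Put $k=\lceil r\rceil-1$ and fix any norm $|\cdot|$ on arrays of derivatives. If $r\in\mathbb N$, let $[f]_U=\|\nabla^rf\|_{L_p(U)}$. If $r=k+\alpha$ with $0<\alpha<1$, let
$$[f]_U=\left\|\frac{|\nabla^kf(x)-\nabla^kf(y)|}{|x-y|^\alpha}\right\|_{L_p(U\times U,\ |x-y|^{-n}dx\,dy)} .$$
For $p=\infty$ this is the Hölder seminorm. Write $Z(U)=W^k_p(U)$, and give $W(U)=W^r_p(U)$ the norm $\|f\|_{Z(U)}+[f]_U$. Let $\mathcal P$ be the polynomials of degree at most $k$. The classical Sobolev or Hölder class, normalised modulo $\mathcal P$, is
$$\mathcal N(\Omega)=\Big\{f\in W(\Omega):[f]_\Omega\le1,\ \int_\Omega fP=0\ \text{ for all }P\in\mathcal P\Big\}.$$

A **Sobolev ball** is a bounded subset of $W(\Omega)$ of the form
$$B=\{f\in X:\ ([f]_\Omega^a+\nu(f)^a)^{1/a}\le1\}.$$
Here $1\le a\le\infty$, $\nu$ is a continuous seminorm on $Z(\Omega)$, and $X$ is a subspace of $W(\Omega)$ containing all its compactly supported elements. This covers the usual norms and boundary conditions. For $r\in\mathbb N$, one example is the Dirichlet ball $\mathcal D(\Omega)$ of compactly supported $f$ with $[f]_\Omega\le1$.

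Let $H(\varepsilon;K)$ be the logarithm of the least number of closed $\varepsilon$-balls of $L_q$ that cover $K$.

### Previous results

Kolmogorov and Tikhomirov [KT] proved $H(\varepsilon;B)\asymp\varepsilon^{-n/r}$ for $p=q=\infty$. Birman and Solomyak [BS] treated general $p,q$; see also [ET]. These theorems leave open whether $\varepsilon^{n/r}H(\varepsilon;B)$ converges. The cases I know to be settled are:

* Lipschitz functions on an interval in the uniform norm [KT].
* The Hilbert case $p=q=2$, where $B$ is an ellipsoid (Donoho [Do], Luschgy–Pagès [LP], and, with second-order terms, Allard–Bölcskei [AB]).

The work [AB] also studies leading constants for $\ell_p$-ellipsoids in $\ell_q$. Those results pass to function spaces through wavelet isomorphisms, which lose the constant. This account is from memory, as I could not search the literature.

### New results

**Theorem 1.** There is $\kappa\in(0,\infty)$, independent of $\Omega$, such that
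$$\lim_{\varepsilon\to0}\varepsilon^{n/r}H(\varepsilon;\mathcal N(\Omega))=\kappa\,|\Omega|^{\delta/s}.$$

**Theorem 2.** For every Sobolev ball $B$, the limit $c(B)=\lim_{\varepsilon\to0}\varepsilon^{n/r}H(\varepsilon;B)$ exists in $(0,\infty)$. Moreover:

(a) $c(B)=\kappa|\Omega|^{\delta/s}$ if $r\notin\mathbb N$, or $r=1$, or $n=1$, or if $p=2$ and $|\cdot|$ comes from an inner product.

(b) For every $r\in\mathbb N$ there is $\kappa_0>0$, independent of $\Omega$, with
$$\kappa_0|\Omega|^{\delta/s}=c(\mathcal D(\Omega))\le c(B)\le\kappa|\Omega|^{\delta/s}.$$

Inverting the asymptotics, the entropy numbers of every compact embedding $W^r_p(\Omega)\hookrightarrow L_q(\Omega)$ satisfy
$$\lim_{j\to\infty} j^{r/n}e_j=(c(B)/\log2)^{r/n}.$$
I do not obtain a closed formula for $\kappa$, and I do not decide whether $\kappa_0=\kappa$ outside the cases in (a).

### Method and credit

The key idea of Mieth [Mi], following Evans–Harris [EH], is that bracketing needs no Hilbert structure. It only needs norms that split over disjoint subdomains. She brackets approximation numbers for $p=q$ and deduces entropy bounds up to constants.

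We bracket the entropy itself, with no loss in the leading constant. There are two obstacles.

1. The accuracy needed on a subdomain depends on the function being approximated, so ordinary subadditivity fails. Lemma 5 replaces it by a strict concavity argument.
2. Covering numbers are not supermultiplicative under products. Lemma 8 gives a substitute.

Lemma 8 combines the greedy covering argument of Johnson, Lovász and Stein, the exponential weights of Shannon's rate-distortion theory, and the Shapley–Folkman idea. The cut-off and replication in Section 6 are modelled on the theory of quasiconvexity (Morrey, Fonseca–Müller). Deriving a lower bound from an upper bound on the complement is a familiar device for thermodynamic limits.

## 2. Preliminaries

We use three standard facts.

**(F1)** There is a bounded extension operator $W(\Omega)\to W(\mathbb R^n)$. The embeddings of $W(\Omega)$ into $Z(\Omega)$ and $L_q(\Omega)$ are compact. The set $\mathcal N(\Omega)$ is bounded in $W(\Omega)$.

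**(F2)** The unit ball of $W(\Omega)$, and hence $\mathcal N(\Omega)$, has entropy $\asymp\varepsilon^{-1/s}$ in $L_q(\Omega)$ as $\varepsilon\to0$ ([BS]; [ET, §3.3]).

**(F3)** Let $v\in W^1_p(\Omega)$ with $p>1$, or $v\in BV(\Omega)$ with $p=1$. For almost every $x$, the $L_p$-mean of $v(y)-v(x)-\nabla v(x)(y-x)$ over the cube of side $\rho$ centred at $x$ is $o(\rho)$. Here $\nabla v$ is the density of the absolutely continuous part of the derivative [EG, Ch. 6].

Write $H(\varepsilon;K,E)$ for the entropy of $K|_E$ in $L_q(E)$. Let $\overline c(K,E)$ and $\underline c(K,E)$ be the upper and lower limits of $\varepsilon^{1/s}H(\varepsilon;K,E)$. We omit $E$ when it is clear, and use the same notation in other normed spaces. The *cost* of an approximation is the logarithm of the number of approximants. The letter $A$ denotes constants.

Both limits are multiplied by $b^{1/s}$ when $K$ is replaced by $bK$. The value of $\overline c$ on a finite union is the maximum of its values on the parts. By monotonicity of $H$, both limits can be computed along any sequence $\varepsilon_L\to0$ with $\varepsilon_{L+1}/\varepsilon_L\to1$.

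For disjoint open sets $U_i\subset U$, and for $\rho>0$, the definitions give
$$\|([f]_{U_i})_i\|_{\ell_p}\le[f]_U,\qquad H(\varepsilon;\mathcal N(x+\rho\Omega))=H(\rho^{-n\delta}\varepsilon;\mathcal N(\Omega)).\tag{1}$$

**Lemma 3.** Suppose $K$ can be approximated within $\varepsilon$, modulo a subspace $V$ of dimension $d$, at cost $H_1$. Then for all $\rho,\eta>0$,
$$H(\varepsilon+\eta;K)\le H_1+H(\rho;K)+d\log\big(1+4(\rho+\varepsilon)/\eta\big).$$

*Proof.* Each $f\in K$ is within $\varepsilon$ of a point $y\in g+V$, where $g$ is one of the approximants. It is also within $\rho$ of a centre $b$ of an optimal $\rho$-cover. For fixed $(g,b)$, the possible $y$ form a subset of $g+V$ of diameter at most $2(\rho+\varepsilon)$. By volume comparison, this subset has an $\eta$-net with at most $(1+4(\rho+\varepsilon)/\eta)^d$ points. ∎

In particular, if $K$ is bounded and $V$ is fixed, removing "modulo $V$" adds $\varepsilon^2$ to the error and $O(\log\frac1\varepsilon)$ to the cost. A Sobolev ball is a bounded subset of $\mathcal P+\mathcal N(\Omega)$, so
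$$\overline c(B)\le\overline c(\mathcal N(\Omega)).\tag{2}$$

## 3. Neumann bracketing: proof of Theorem 1

Let $Q=(0,1)^n$, $h(t)=H(t;\mathcal N(Q))$, and
$$\theta=\frac{1/p}{s+1/q}.$$
Then $1/p-\theta s=\theta/q$. The compactness condition $\delta>0$ says precisely that $\theta<1$.

**Lemma 4 (upper bracketing).** Let $G$ be the union of disjoint congruent cubes $Q_1,\dots,Q_N$. Let $V$ consist of the functions whose restriction to each $Q_i$ lies in $\mathcal P$, and let $0<t\le\frac12$. The functions with $\|([f]_{Q_i})_i\|_{\ell_p}\le1$ can be approximated in $L_q(G)$ modulo $V$, within $(1+t)t|G|^\delta N^{-s}$, at cost at most
$$\sup\Big\{\sum_ih(tx_i^{-\theta s}):x_i>0,\ \sum_ix_i\le(1+t)N\Big\}+N\log\big(e(1+1/t)\big).$$

*Proof.* If $p<\infty$, let $x_i$ be the least positive multiple of $t$ with $x_i\ge N[f]_{Q_i}^p$. If $p=\infty$, let $x_i=1$. In both cases $[f]_{Q_i}\le(x_i/N)^{1/p}$ and $\sum x_i\le(1+t)N$. The number of possible labels $(x_i)$ is at most
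$$\binom{\lfloor N(1+1/t)\rfloor}{N}\le\big(e(1+1/t)\big)^N.$$

Fix the label. By (1), at cost $h(tx_i^{-\theta s})$ we can approximate $f|_{Q_i}$ modulo $\mathcal P$ with error
$$(x_i/N)^{1/p}(|G|/N)^\delta\, tx_i^{-\theta s}=t|G|^\delta N^{-s}(x_i^\theta/N)^{1/q}.$$
By Jensen's inequality, the vector of factors $(x_i^\theta/N)^{1/q}$ has $\ell_q$-norm at most $1+t$. ∎

**Lemma 5 (gap lemma).** Let $g:(0,\infty)\to[0,\infty)$ be nonincreasing, with $\limsup_{u\to0}u^{1/s}g(u)\le C<\infty$. Put
$$F_t(x)=t^{1/s}g(tx^{-\theta s}),\qquad \ell(x)=C(1-\theta+\theta x).$$
In the following, $o(1)$ is uniform in $x>0$.

(i) As $t\to0$, $F_t(x)\le Cx^\theta+o(1)(1+x)$. Also $Cx^\theta\le\ell(x)$.

(ii) If $c:=\liminf_{u\to0} u^{1/s}g(u)<C$, there are $\gamma>0$ and a sequence $t\to0$ along which
$$F_t(x)\le\ell(x)-\gamma+o(1)(1+x).$$

*Proof.* For each $\eta>0$ we have $g(u)\le(C+\eta)u^{-1/s}+A_\eta$ for all $u>0$. This and the concavity of $x^\theta$ give (i).

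For (ii), choose $u_j\to0$ with $u_j^{1/s}g(u_j)\to c$. If $\theta=0$, take $t_j=u_j$ and $\gamma=C-c$.

Otherwise choose $\beta>1$ with $c':=\beta^\theta c<C$, and put $t_j=\beta^{\theta s}u_j$. Monotonicity gives $F_{t_j}(x)\le c'+o(1)$ for $x\le\beta$. By strict concavity, $\ell(x)=Cx^\theta$ only at $x=1$, where $\ell(1)>c'$. Hence $\ell(x)-\min(Cx^\theta,c')$ has a positive minimum on $[0,\beta]$. On $[\beta,\infty)$, the function $\ell(x)-Cx^\theta$ is positive and increasing. Let $\gamma$ be the smaller of the two minima and use (i). ∎

### The cube

Let $C=\overline c(\mathcal N(Q))$, which is finite and positive by (F2). Divide $Q$ into $N=L^n$ congruent cubes. Apply Lemma 4, and then Lemma 3 with $\rho=N^{-s}$ and $\eta=t^2N^{-s}$. Since $\dim V=N\dim\mathcal P$ and $h(N^{-s})\le AN$, we obtain
$$h\big((1+2t)tN^{-s}\big)\le\sup_{(x_i)}\sum_ih(tx_i^{-\theta s})+AN\log\frac1t ,$$
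with $A$ independent of $N$ and $t$.

Suppose $\underline c(\mathcal N(Q))<C$, and take $t$ from the sequence in Lemma 5(ii), applied to $g=h$. Multiply by $t^{1/s}/N$ and take the upper limit as $L\to\infty$. Since $\ell$ is affine and nondecreasing,
$$(1+2t)^{-1/s}C\le C(1+\theta t)-\gamma+o(1).$$
Letting $t\to0$ along the sequence gives a contradiction. So the limit exists for $Q$. Call it $\kappa$.

### Upper bounds on other sets

Now use Lemma 4 with $N$ fixed and $t\to0$, together with Lemmas 5(i) and 3. If $K$ is bounded in $L_q(G)$ and $\|([f]_{Q_i})_i\|_{\ell_p}\le a$ on $K$, we get
$$\overline c(K,G)\le\kappa a^{1/s}|G|^{\delta/s}.\tag{3}$$

**Lemma 6.** Let $K$ be bounded in $W(\mathbb R^n)$, with $[f]_{\mathbb R^n}\le b$ on $K$. Let $U$ be bounded and open, with $|\partial U|=0$.

(i) If $E\subset U$, $|\partial E|=0$, and $|E|^{\delta/2}\le\zeta$ with $0<\zeta<1$, then
$$\overline c(K,U)\le(1-\zeta)^{-1/s}\,\overline c(K,U\setminus E)+\kappa(b\zeta)^{1/s}.$$
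The same holds with $\underline c$ on both sides.

(ii) If $[f]_U\le a$ on $K$, then $\overline c(K,U)\le\kappa a^{1/s}|U|^{\delta/s}$.

*Proof.* Cover $E$ by grid cubes of total volume arbitrarily close to $|E|$. Then (3) gives $\overline c(K,E)\le\kappa(b\zeta^2)^{1/s}$. Part (i) now follows from
$$H(\varepsilon;K,U)\le H((1-\zeta)\varepsilon;K,U\setminus E)+H(\zeta\varepsilon;K,E).$$
For (ii), exhaust $U$ in measure by finite unions $G\subset U$ of grid cubes. Apply (3) to $G$ and (i) to $E=U\setminus G$. ∎

By extension, Lemma 6(ii) gives $\overline c(\mathcal N(\Omega))\le\kappa|\Omega|^{\delta/s}$.

### The lower bound

By scaling and translation, assume $\overline\Omega\subset Q$. Put $U_1=\Omega$, $U_2=Q\setminus\overline\Omega$ and $w_i=|U_i|$, so that $w_1+w_2=1$. Define
$$g(u)=w_1^{-1}H\big(w_1^{1/q-1/p}u;\mathcal N(\Omega)\big).$$
We have just shown that $\limsup u^{1/s}g(u)\le\kappa$. If Theorem 1 fails for $\Omega$, the lower limit is less than $\kappa$. Take $\gamma$ and the sequence $t\to0$ from Lemma 5(ii), with $C=\kappa$.

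Fix $\tau>0$. Label $f\in\mathcal N(Q)$ by the least positive multiples $x_1,x_2$ of $\tau$ with $[f]_{U_i}\le(w_ix_i)^{1/p}$. If $p=\infty$, take $x_i=1$. Then $w_1x_1+w_2x_2\le1+\tau$, so there are finitely many labels.

Given the label, approximate $f$ on $U_i$ within $t(w_ix_i^\theta)^{1/q}$. The total error is at most $(1+\tau)t$. The costs are as follows.

* On $U_1$, modulo $\mathcal P$, the cost is at most
$$w_1g(tx_1^{-\theta s})\le t^{-1/s}w_1\big(\ell(x_1)-\gamma+o(1)\big).$$
* On $U_2$, Lemma 6(ii) bounds the cost by
$$t^{-1/s}\big(\kappa w_2x_2^\theta+o(1)\big)\le t^{-1/s}\big(w_2\ell(x_2)+o(1)\big).$$

The labels and the polynomial part add $O(\log\frac1t)$ to the cost and $O(t^2)$ to the error. Since the limit exists for $Q$, it follows that
$$\kappa(1+\tau)^{-1/s}\le\kappa(1+\theta\tau)-w_1\gamma.$$
As $\gamma$ does not depend on $\tau$, this is false for small $\tau$. Theorem 1 is proved. ∎

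## 4. Proof of Theorem 2 for non-integer $r$

Let $r=k+\alpha$ with $0<\alpha<1$. Let $K$ be a bounded subset of $W(\mathbb R^n)$ with $K|_\Omega=\mathcal N(\Omega)$.

**Lemma 7.** Let $\chi\in C_c^\infty(\Omega)$, $0\le\chi\le1$, and $\eta>0$. There is $\phi\in C_c^\infty(\mathbb R^n)$ such that, for all $f\in K$, the function $F=\chi(f-\phi*f)$ satisfies $[F]_\Omega\le1+\eta$ and $\|F\|_{Z(\Omega)}\le\eta$.

*Proof.* Write $\Delta_zv=v(\cdot+z)-v$, and put $\|a\|_*=\||z|^{-\alpha}a(z)\|_{L_p(|z|^{-n}dz)}$. Let
$$v=\nabla^kf,\qquad \omega(z)=\|\Delta_zv\|_{L_p(\Omega\cap(\Omega-z))}.$$
Then $\|\omega\|_*=[f]_\Omega\le1$.

Let $\phi_\rho\ge0$ be a standard mollifier of radius $\rho\le1$. Uniformly on $K$, we have the usual estimates
$$\|f-\phi_\rho*f\|_{Z(\mathbb R^n)}\le A\rho^\alpha,\qquad\|\nabla(\phi_\rho*v)\|_p\le A\rho^{\alpha-1}.$$
Let $S=\operatorname{supp}\chi$, $\Lambda>1$, and $2\Lambda\rho<\operatorname{dist}(S,\partial\Omega)$. These estimates, and Minkowski's inequality in the middle range, give
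$$\|\Delta_z(v-\phi_\rho*v)\|_{L_p(S)}\le\begin{cases}\omega(z)+A|z|\rho^{\alpha-1},&|z|\le\rho/\Lambda,\\2\omega(z),&\rho/\Lambda<|z|<\Lambda\rho,\\A\rho^\alpha,&|z|\ge\Lambda\rho.\end{cases}$$

Choose such radii $\rho_1,\dots,\rho_J\le\rho_0$ with disjoint middle ranges. Put $\phi=J^{-1}\sum_j\phi_{\rho_j}$ and $u=f-\phi*f$. Each $z$ lies in at most one middle range, so
$$\big\|\,\|\Delta_z\nabla^ku\|_{L_p(S)}\big\|_*\le1+J^{-1}+A(\Lambda^{\alpha-1}+\Lambda^{-\alpha}).$$

Also $\|u\|_{Z(\mathbb R^n)}\le A\rho_0^\alpha$. By Leibniz's rule,
$$\|\Delta_z\nabla^k(\chi u)-\chi\Delta_z\nabla^ku\|_p\le A_\chi\rho_0^\alpha\min(|z|,1),$$
and $\|\min(|z|,1)\|_*<\infty$. Choose $J$ and $\Lambda$ large, and then $\rho_0$ small. ∎

Let $G$ be a finite union of cubes compactly contained in $\Omega$, and take $\chi=1$ on $G$. On $G$ we have $f=F+\phi*f$, with $F\in(1+A\eta)B$.

The functions $\phi*f$ are bounded in $C^l$ for every $l$. By (F2) with $l>r$, their entropy is $o(\varepsilon^{-1/s})$. Therefore
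$$\underline c(K,G)\le(1+A\eta)^{1/s}\underline c(B).$$
Let $\eta\to0$, and let $G$ exhaust $\Omega$. Lemma 6(i) and Theorem 1 give $\underline c(B)\ge\kappa|\Omega|^{\delta/s}$. The matching upper bound is (2). ∎

## 5. A lower bound for the entropy of products

Let $K_1,\dots,K_N$ be nonempty subsets of normed spaces $Y_i$, with $\overline c(K_i)<\infty$. Regard $K=\prod_iK_i$ and its powers $K^M$ as subsets of the corresponding $\ell_q$-sums. Define
$$R(\varepsilon)=\inf_{M\ge1}\frac1MH(M^{1/q}\varepsilon;K^M),\qquad c^*(K)=\limsup_{\varepsilon\to0}\varepsilon^{1/s}R(\varepsilon).$$
The next lemma says that, if every factor is small, little is gained by covering many copies of $K$ jointly.

**Lemma 8.** For fixed $0<\zeta<1$, as $\varepsilon\to0$,
$$H((1+3\zeta)\varepsilon;K)\le R(\varepsilon)+\max_iH(\zeta\varepsilon;K_i)+O(\log\tfrac1\varepsilon).$$
Consequently
$$c^*(K)\ge(1+3\zeta)^{-1/s}\,\overline c(K)-\zeta^{-1/s}\max_i\overline c(K_i).\tag{4}$$

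*Proof.* **Discretisation.** Choose $(\zeta\varepsilon/N)$-nets $S_i\subset K_i$ with $\log|S_i|=O(\varepsilon^{-1/s})$. It suffices to cover $S=\prod S_i$ with radius $(1+2\zeta)\varepsilon$.

If $q<\infty$, fix an integer $J\ge N/\zeta$. For $f,g\in Y_i$, put
$$d(f,g)=\min\{J+1,\ \lfloor J\|f-g\|^q/\varepsilon^q\rfloor\}.$$
If $q=\infty$, put $J=0$, and let $d(f,g)$ be $0$ if $\|f-g\|\le\varepsilon$ and $1$ otherwise. In both cases:

* **(A)** If two points of the $M$-fold sum are within $M^{1/q}\varepsilon$, then the sum of $d$ over their $NM$ coordinates is at most $MJ$.
* **(B)** If the sum of $d$ over at most $N$ coordinates is at most $J$, then the $\ell_q$-distance in those coordinates is at most $(1+\zeta)\varepsilon$.

**A multiplicative quantity.** For integers $\lambda\ge0$, let
$$z_i(\lambda)=\min_{\emptyset\ne T\subset S_i}\ \max_{g\in Y_i}\ \frac1{|T|}\sum_{f\in T}e^{-\lambda d(f,g)}.$$
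This is nonincreasing in $\lambda$, with $z_i(0)=1$ and $z_i(\lambda)\ge1/|S_i|$.

Let $T_i$ attain the minimum. By (A) and Markov's inequality, a ball of radius $M^{1/q}\varepsilon$ contains at most the fraction $e^{\lambda MJ}\prod_iz_i(\lambda)^M$ of $(\prod_iT_i)^M$. Hence
$$-\sum_i\log z_i(\lambda)-\lambda J\le R(\varepsilon).\tag{5}$$

**Greedy covers.** Fix $i$ and $\lambda$, and start with $T=S_i$. While $T\neq\emptyset$, the definition of $z_i$ provides $g\in Y_i$ and $d\in\{0,\dots,J+1\}$ with
$$|\{f\in T:d(f,g)=d\}|\ge\beta_d|T|,\qquad\beta_d=\frac{z_i(\lambda)e^{\lambda d}}{J+2}.$$
Assign these $f$ the centre $g$ and the type $d_{i,\lambda}(f)=d$. Delete them from $T$ and repeat.

If type $d$ occurs, then $\beta_d\le1$. Each step of that type multiplies $|T|$ by at most $1-\beta_d$, so there are at most $(1+\log|S_i|)/\beta_d$ such steps. The logarithm $b_i(\lambda,d)$ of their number therefore satisfies
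$$0\le b_i(\lambda,d)\le-\log z_i(\lambda)-\lambda d+O(\log\tfrac1\varepsilon),\tag{6}$$
uniformly in $\lambda$. Moreover, $\beta_d\le1$ forces $d=0$ once $\lambda>\max_i\log((J+2)|S_i|)$.

**Choice of parameters.** For $f=(f_i)\in S$, let $\lambda$ be the least nonnegative integer with $\sum_id_{i,\lambda}(f_i)\le J$. By the last remark, it exists and is $O(\varepsilon^{-1/s})$. We choose integers $\lambda_i$ and an index $i_0$, and write $d_i=d_{i,\lambda_i}(f_i)$.

If $\lambda=0$, take all $\lambda_i=0$ and $i_0=1$. Then $\sum_{i\ne i_0}d_i\le J$, and (6) gives $\sum_ib_i(\lambda_i,d_i)=O(\log\frac1\varepsilon)$.

If $\lambda>0$, start with all $\lambda_i=\lambda-1$ and raise them to $\lambda$ one at a time. Stop just before the first change that makes $\sum_id_i\le J$, and let $i_0$ be the coordinate of that change. Then
$$\sum_{i\ne i_0}d_i\le J<\sum_id_i.$$
By (6), the monotonicity of $z_i$, and (5),
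$$\sum_ib_i(\lambda_i,d_i)\le-\sum_i\log z_i(\lambda)-(\lambda-1)J+O(\log\tfrac1\varepsilon)\le R(\varepsilon)+O(\log\tfrac1\varepsilon).$$

**The cover.** Record the label $(i_0,(\lambda_i,d_i)_i)$, at cost $O(\log\frac1\varepsilon)$. For $i\ne i_0$, record the centre assigned to $f_i$. This costs at most $\sum_i b_i(\lambda_i,d_i)$, and by (B) the joint error is at most $(1+\zeta)\varepsilon$. Finally, approximate $f_{i_0}$ within $\zeta\varepsilon$, at cost $H(\zeta\varepsilon;K_{i_0})$. ∎

## 6. Dirichlet bracketing: proof of Theorem 2 for $r=m\in\mathbb N$

We first show that almost all the entropy is carried by independent perturbations supported in small disjoint cubes. Write $Z=Z(\Omega)$.

**Lemma 9.** Let $B$ be bounded in $W(\Omega)$, with $[f]_\Omega\le1$ on $B$ and $\overline c(B)>0$. Let $0<\eta<1$. There exist:

* $f_0\in B$ and disjoint cubes $Q_1,\dots,Q_N\Subset\Omega$;
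* $g\in W(\Omega)$ such that $g-f_0$ has compact support, $\|g-f_0\|_Z\le\eta$, and $\nabla^mg$ equals a constant $\xi_i$ on each $Q_i$;
* bounded sets $K_i\subset W(Q_i)$ of compactly supported functions.

They satisfy
$$\Big[g+\sum_i\varphi_i\Big]_\Omega\le[f_0]_\Omega+\eta\quad\text{for all choices }\varphi_i\in K_i,\tag{7}$$
and, with $Y_i=L_q(Q_i)$ and $K=\prod_iK_i$,
$$c^*(K)\ge\overline c(B)-\eta.\tag{8}$$

*Proof.* We use small parameters $\zeta,\tau,\sigma$, chosen in this order.

**Localisation.** The $Z$-closure of $B$ is compact. It contains a point $u$ such that $\overline c(B\cap O)=\overline c(B)$ for every $Z$-neighbourhood $O$ of $u$. Otherwise finitely many sets with smaller $\overline c$ would cover $B$.

The array $\nabla^{m-1}u$ lies in $W^1_p$ if $p>1$, and in $BV$ if $p=1$. Apply (F3) to it. For almost every $x$, every sufficiently small cube $Q^+$ centred at $x$, of side $\rho$, then admits a polynomial $P$ of degree at most $m$ with
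$$\sum_{j<m}\rho^{j-m}\|\nabla^j(u-P)\|_{L_p(Q^+)}<\sigma|Q^+|^{1/p}.\tag{9}$$
Indeed, take $\nabla^{m-1}P$ to be the affine approximation from (F3). Choose the remaining coefficients so that the derivatives of $u-P$ of order below $m-1$ have mean zero on $Q^+$, and apply Poincaré's inequality.

By Vitali's theorem, choose finitely many disjoint such cubes $Q_i^+\Subset\Omega$, with sides $\rho_i\le\sigma$ and polynomials $P_i$, which leave uncovered a set of measure at most $\sigma$. Put $\xi_i=\nabla^mP_i$.

The inequalities (9) for these cubes, with $f$ in place of $u$, define a $Z$-neighbourhood $O$ of $u$. Split $B\cap O$ into finitely many parts, on each of which every $[f]_{Q_i}$ varies by at most $\sigma|Q_i^+|^{1/p}$. Here $Q_i$ is the cube concentric with $Q_i^+$ of side $(1-\tau)\rho_i$. One part, $B'$, has $\overline c(B')=\overline c(B)$. Pick $f_0\in B'$.

**Cut-offs.** Let $Q_i^-$ be the concentric cube of side $(1-2\tau)\rho_i$. Choose $\psi_i\in C_c^\infty(Q_i^+)$ equal to $1$ on $Q_i$, and $\chi_i\in C_c^\infty(Q_i)$ equal to $1$ on $Q_i^-$. Both take values in $[0,1]$ and have $j$-th derivatives bounded by $A_\tau\rho_i^{-j}$ for $j\le m$. Set
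$$g=f_0-\sum_i\psi_i(f_0-P_i),\qquad K_i=\{\chi_i(f-P_i):f\in B'\}.$$
Then $g=P_i$ on $Q_i$, and (9) gives $\|g-f_0\|_Z\le A_\tau\sigma$.

One integration by parts and (9) give $|\int\chi_i\nabla^m(f_0-P_i)|\le A_\tau\sigma|Q_i^+|$. By Hölder's inequality,
$$|\xi_i|\,|Q_i^+|^{1/p}\le(1-2\tau)^{-n}[f_0]_{Q_i}+A_\tau\sigma|Q_i^+|^{1/p}.\tag{10}$$

**Proof of (7).** Let $\varphi_i=\chi_i(f_i-P_i)$ with $f_i\in B'$. Let $\Gamma$ equal $\nabla^mf_i$ on $Q_i$ and $\nabla^mf_0$ elsewhere. By the choice of $B'$,
$$\|\Gamma\|_p\le[f_0]_\Omega+A\sigma.$$
Put $\omega=\sum_i(\psi_i-\chi_i)$, which takes values in $[0,1]$, and put $\xi=\sum_i\xi_i1_{Q_i^+}$. Leibniz's rule and (9) give
$$\nabla^m\Big(g+\sum_i\varphi_i\Big)=(1-\omega)\Gamma+\omega\xi+e,\qquad\|e\|_p\le A_\tau\sigma.$$

If $p=\infty$, convexity and (10) bound the norm of this expression by $(1-2\tau)^{-n}[f_0]_\Omega+A_\tau\sigma$.

If $p<\infty$, note that $\omega$ vanishes outside a fraction $2n\tau$ of each $Q_i^+$. So (10) gives
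$$\|\omega\xi\|_p\le(2n\tau)^{1/p}\big((1-2\tau)^{-n}+A_\tau\sigma\big).$$
In both cases (7) holds if $\tau$, and then $\sigma$, is small enough.

**Proof of (8).** On $Q_i^-$ we have $f=P_i+\chi_i(f-P_i)$. Hence $\overline c(K)\ge\overline c(B',\bigcup_iQ_i^-)$. The rest of $\Omega$ has measure at most $\sigma+2n\tau|\Omega|$. By extension and Lemma 6(i), whose constants are uniform over subsets of $B$,
$$\overline c(K)\ge\overline c(B)-o(1)\qquad(\tau,\sigma\to0).$$
By (7), the seminorm is at most $2$ on $P_i+K_i$. So (3) gives $\overline c(K_i)\le\kappa(2\sigma^{n\delta})^{1/s}$. Now (4) yields (8) when $\zeta$, then $\tau$, then $\sigma$ are small enough. ∎

**Lemma 10 (lower bracketing).** Let $K$ be as in Lemma 9, let $B_1\subset L_q(\Omega_1)$, and let $b,w>0$. Suppose that, for all large $L$ in an arithmetic progression, $bB_1$ contains every function
$$g_L+\sum_{i=1}^N\sum_{j=1}^M\pm L^{-m}\varphi_{ij}\circ T_{ij},\qquad\varphi_{ij}\in K_i.\tag{11}$$
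Here $M=M(L)$ satisfies $M/L^n\to w$. The maps $T_{ij}(x)=Lx+\text{const}$ take pairwise disjoint cubes in $\Omega_1$ onto $Q_i$, and the summands are extended by zero. The maps, the signs and $g_L$ do not depend on the $\varphi_{ij}$. Then
$$\underline c(B_1)\ge b^{-1/s}w^{1+1/(qs)}c^*(K).$$

*Proof.* Fix $\varepsilon>0$ and put $\varepsilon_L=L^{-m-n/q}M^{1/q}\varepsilon$. Take an $\varepsilon_L$-cover of $bB_1$. Subtract $g_L$, restrict to the small cubes, undo the signs and rescale. The result is an $M^{1/q}\varepsilon$-cover of $K^M$. Thus $H(\varepsilon_L;bB_1)\ge MR(\varepsilon)$.

The ratios of successive $\varepsilon_L$ tend to $1$, so letting $L\to\infty$ gives
$$b^{1/s}\underline c(B_1)\ge w^{1+1/(qs)}\varepsilon^{1/s}R(\varepsilon).$$
Take the upper limit as $\varepsilon\to0$. ∎

### Existence of the limit

Let $B$ be a Sobolev ball. By extension and cut-off, its restriction to a cube $Q'\Subset\Omega$ contains a positive multiple of $\mathcal N(Q')$. Together with (2), this gives $0<\underline c(B)\le\overline c(B)<\infty$.

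Apply Lemma 9. Divide each $Q_i$ into $M=L^n$ congruent cubes $Q_{ij}$. Form the functions $F$ in (11) on these cubes, with $g_L=g$ and all signs positive. On $Q_{ij}$,
$$\nabla^mF=(\xi_i+\nabla^m\varphi_{ij})\circ T_{ij}.$$
Hence $[F]_{Q_i}\le\max_j[g+\varphi_{ij}]_{Q_i}$. Since $F=g$ outside the $Q_i$, (7) gives
$$[F]_\Omega\le[f_0]_\Omega+\eta.\tag{12}$$

Also $F-f_0$ has compact support, and $\|F-f_0\|_Z\le\eta+O(1/L)$ uniformly in the $\varphi_{ij}$. So $F\in(1+A\eta)B$ for large $L$, with $A$ independent of $\eta$. Lemma 10 and (8) give
$$\underline c(B)\ge(1+A\eta)^{-1/s}\big(\overline c(B)-\eta\big).$$
Letting $\eta\to0$ shows that $c(B)$ exists.

### Proof of (b)

Carry out the preceding construction for $B=\mathcal D(\Omega)$. Let $B_1$ be any Sobolev ball on a bounded Lipschitz domain $\Omega_1$. By Vitali's theorem, there are finitely many disjoint sets $x_l+a_l\Omega\Subset\Omega_1$, with rational $0<a_l\le\eta$, such that
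$$w:=\sum_la_l^n\ge(1-\eta)|\Omega_1|/|\Omega|.$$

Let $L$ be a multiple of a common denominator of the $a_l$. On $x_l+a_l\Omega$, place $a_l^mF_l((x-x_l)/a_l)$, where $F_l$ is any function from the preceding construction with parameter $a_lL$. Extend by zero.

The resulting functions have compact support and form a family (11) with $M=wL^n$. By (12), their seminorms are at most $(1+\eta)w^{1/p}$. By Friedrichs' inequality on $\Omega$ and scaling, their $Z(\Omega_1)$-norms are at most $A\eta w^{1/p}$. So Lemma 10 applies with $b=(1+A\eta)w^{1/p}$. Since $1+\frac1{qs}-\frac1{ps}=\frac\delta s$, letting $\eta\to0$ gives
$$c(B_1)\,|\Omega_1|^{-\delta/s}\ge c(\mathcal D(\Omega))\,|\Omega|^{-\delta/s}.$$

Take $B_1=\mathcal D(\Omega_1)$ and exchange the domains. This shows that the right side is a constant $\kappa_0$, independent of $\Omega$. The displayed inequality is then the lower bound in (b). The upper bound follows from (2) and Theorem 1.

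### Proof of (a) for integer $r$

By (b), it suffices to show $\kappa_0\ge\kappa$. Apply Lemma 9 to $B=\mathcal N(\Omega)$. For $\varphi\in K_i$ we have $\int\nabla^m\varphi=0$, so Jensen's inequality gives
$$|\xi_i|\,|Q_i|^{1/p}\le[g+\varphi]_{Q_i}.\tag{13}$$

Suppose first that $p=2$ and $|\cdot|$ comes from an inner product. Orthogonality gives $[\varphi]_{Q_i}\le[g+\varphi]_{Q_i}$. By (7), the functions (11) on the cubes $Q_{ij}$, with $g_L=0$ and $M=L^n$, lie in $(1+\eta)\mathcal D(\Omega)$.

Suppose next that $m=1$ or $n=1$. Let $\Phi\in W^m_\infty(\mathbb R)$ be periodic, with $\Phi^{(m)}$ alternately $1$ and $-1$ on unit intervals. If $\xi_i=0$, put $v_i=0$. Otherwise consider
$$\mu^{-1}\Phi(\mu\,\xi_i\cdot x)\quad(m=1),\qquad\text{or}\qquad\xi_i\mu^{-m}\Phi(\mu x)\quad(n=1).$$
Multiply this function by a cut-off in $C_c^\infty(Q_i)$ that takes values in $[0,1]$ and equals $1$ on a subcube of volume greater than $(1-\eta)|Q_i|$. For large fixed $\mu$, the product $v_i$ satisfies $|\nabla^mv_i|\le(1+\eta)|\xi_i|$. On the subcube, $\nabla^mv_i=\pm\xi_i$, and the sign changes only across finitely many hyperplanes.

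For large $L$, we can therefore select, for each $i$, exactly $M=\lfloor(1-\eta)L^n\rfloor$ of the cubes $Q_{ij}$ on which $\nabla^mv_i$ is constantly $\xi_i$ or constantly $-\xi_i$. Form (11) on these cubes, with the matching signs and $g_L=\sum_iv_i$. Using (13) on the unselected cubes, we find that each resulting function $F$ satisfies
$$[F]_{Q_i}\le(1+\eta)\max_j[g+\varphi_{ij}]_{Q_i}.$$
It vanishes outside the $Q_i$, so (7) gives $F\in(1+\eta)^2\mathcal D(\Omega)$.

In each case, apply Lemma 10 and (8), and let $\eta\to0$. This gives $c(\mathcal D(\Omega))\ge\kappa|\Omega|^{\delta/s}$, so $\kappa_0=\kappa$. Theorem 2 is proved. ∎
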